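# Power laws at the ergodicity breaking transition of the North-East model

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the North-East model on $\mathbb Z^2$, a site may be resampled only when its northern and eastern neighbours are both empty. It is the simplest kinetically constrained model that loses ergodicity at a positive density $q_c$ of empty sites. Its relaxation time in a square of side $L$ is known to be bounded for $q>q_c$ and exponential in $L$ for $q<q_c$.

We prove that at $q_c$ this time is polynomial in $L$. We also prove that in infinite volume the relaxation time and the mean infection time are $(q-q_c)^{-\Theta(1)}$ as $q\downarrow q_c$, and that at $q_c$ the tail of the infection time lies between two powers of time. To our knowledge, critical power laws of this kind had been established only on trees. The main tool is a long-range constrained Poincaré inequality in which the price of a constraint is measured by the number of columns it inspects rather than the number of sites.

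## 1. Introduction

A kinetically constrained model (KCM) is a spin flip dynamics on $\mathbb Z^d$ in which each site is empty or occupied. At rate one, a site tries to replace its state by a fresh one, which is empty with probability $q$ and occupied with probability $p=1-q$. The attempt succeeds only if a prescribed pattern of nearby sites is empty. Physicists use these processes as caricatures of glass-forming liquids; see [9] for an account. Each KCM has a threshold $q_c$, that of an associated bootstrap percolation, below which some sites are blocked forever [1]. A basic problem is to understand how the dynamics slows down as $q\downarrow q_c$.

For two-dimensional models with $q_c=0$, this problem is now understood in great detail, following the universality results of Martinelli, Morris and Toninelli [13] and the later work surveyed in [9]. Much less is known when $q_c>0$, that is, when the model has a true ergodicity breaking transition.

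The prototype is the *North-East model* of Reiter, Mauch and Jäckle [17], in which $v\in\mathbb Z^2$ can be updated iff $v+\vec e_1$ and $v+\vec e_2$ are empty. A site is blocked forever when an infinite oriented path of occupied sites starts at one of these two neighbours. Hence $q_c=1-p_c$, where $p_c$ is the threshold of oriented site percolation.

Kordzakhia and Lalley [10] proved that the process is mixing for $q\ge q_c$. Cancrini, Martinelli, Roberto and Toninelli [1] showed that the relaxation time in a square of side $L$ with empty boundary is bounded when $q>q_c$ and exponential in $L$ when $q<q_c$. They also showed that the infinite-volume spectral gap vanishes at $q_c$. The mixing time for $q>q_c$ was studied in [5] and, recently, in [4].

These works leave the transition itself open. As far as we know, no upper bound better than exponential in $L$ has been proved at $q_c$, and no bound polynomial in $(q-q_c)^{-1}$ near $q_c$. On a rooted tree the analogous model does obey power laws [3, 14], but the proofs rely on the recursive structure of the tree.

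**Question.** *Do the time scales of the North-East model obey power laws at, and close to, its transition?*

We show that they do. Precise statements are given in Section 2.3.

**At the transition.** *The relaxation time in a square of side $L$ lies between $L^{2-o(1)}$ and $L^{O(1)}$. In infinite volume, the probability that the origin stays occupied until time $t$ is $t^{-\Theta(1)}$.*

**Near the transition.** *As $q\downarrow q_c$, the relaxation time and the mean infection time of the origin are $(q-q_c)^{-\Theta(1)}$.*

The first statement is a counterpart, for KCM, of the theorem of Lubetzky and Sly [12] on the critical planar Ising model. As in their work, the static input is a crossing estimate valid at all scales. Here it is the box-crossing property of Duminil-Copin, Tassion and Teixeira [7].

The dynamical argument follows the strategy of [13], which builds on [15]. One first inserts in the Poincaré inequality a long-range constraint that is very likely to hold. One then removes it by an East-like mechanism, which brings empty sites to the place where they are needed through logarithmically many nested steps. Our main new ingredient is a stronger form of the first step, Theorem 3.1. It can be applied at every scale while losing only a constant factor each time.

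### 1.1. Notation

We write $\mu$ for the product measure under which each site is occupied with probability $p$. For a set $S$ of sites, $\mu_S$ and $\operatorname{Var}_S$ denote the mean and variance with respect to the variables in $S$, and $\|\cdot\|$ is the norm of $L^2(\mu)$. The constants $c,C>0$, and those implicit in $O(\cdot)$, $\Omega(\cdot)$ and $\Theta(\cdot)$, are absolute unless stated otherwise.

## 2. The North-East model and main results

### 2.1. Oriented percolation

The map $(x_1,x_2)\mapsto(x_1-x_2,x_1+x_2)$ identifies $\mathbb Z^2$ with
$$\mathbb L=\{(x,y)\in\mathbb Z^2: x+y\text{ even}\},$$
and we work in these coordinates. The site $(x,y)$ lies in *row* $y$, and its *children* are $(x\pm1,y+1)$. A *path* is a sequence of sites, each a child of the previous one. It is *open* if all its sites are occupied. Two paths that exchange their left-right order must meet.

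The threshold $p_c$ for the existence of infinite open paths lies in $(0,1)$; see [8] for background. Let $\theta_n=\theta_n(p)$ be the probability that an open path with $n$ sites starts at a child of the origin, with $\theta_0=1$.

### 2.2. The dynamics and its time scales

Let $c_v$ be the indicator that both children of $v$ are empty. The North-East model is reversible for $\mu$, with generator and Dirichlet form
$$\mathcal Lf=\sum_v c_v(\mu_vf-f),\qquad \mathcal D(f)=\sum_v\mu\big(c_v\operatorname{Var}_vf\big).$$
The *relaxation time* $T_{\rm rel}(q)$ is the best constant in the inequality $\operatorname{Var}(f)\le T_{\rm rel}(q)\,\mathcal D(f)$ for local functions $f$.

For a finite set $U$, we define $T_{\rm rel}(q,U)$ in the same way, with all sites outside $U$ held empty. We write $\Lambda_L$ for the square $\{0,\dots,L-1\}^2$ of the original lattice, and we set
$$T(n)=\sup\big\{T_{\rm rel}(q,U): U\text{ finite and contained in $n$ consecutive rows}\big\}.$$

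The *infection time* $\tau_0$ is the first time at which the origin is empty. For the stationary process one has [2, Theorem 4.7]
$$\mathbb E_\mu(\tau_0)\le T_{\rm rel}(q)/q. \tag{2.1}$$

### 2.3. Results

**Theorem 1 (Critical square).** *There is $z<\infty$ such that $T(n)\le Cn^z$ for all $q\ge q_c$ and all $n\ge1$. Moreover, for all $L\ge2$,*
$$\frac{cL^2}{(\log L)^2}\le T_{\rm rel}(q_c,\Lambda_L)\le CL^z .$$

Every configuration of $\Lambda_L$ has probability at least $e^{-CL^2}$ at $q_c$. The critical mixing time from the worst initial state is therefore $O(L^{z+2})$.

**Theorem 2 (Approach to the transition).** *As $\delta=q-q_c\downarrow0$,*
$$\Omega(\delta^{-2})\le T_{\rm rel}(q)\le\delta^{-O(1)}\qquad\text{and}\qquad \Omega\Big(\frac{1}{\delta\log^2(1/\delta)}\Big)\le\mathbb E_\mu(\tau_0)\le\delta^{-O(1)} .$$

**Theorem 3 (Critical decay).** *Let $q=q_c$. There is $b>0$ such that, for all $t\ge2$,*
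$$\frac{c}{\sqrt t\,\log t}\le\mathbb P_\mu(\tau_0>t)\le Ct^{-b}.$$
*Furthermore, every local function $g$ satisfies $\operatorname{Var}(e^{t\mathcal L}g)\le C_g\,t^{-b}$.*

Our upper and lower exponents do not match, and the value of $z$ given by the proof is very large. We expect a dynamical exponent to exist, but we do not prove this.

**Conjecture 4.** *There is $z_*$ such that $T_{\rm rel}(q_c,\Lambda_L)=L^{z_*+o(1)}$.*

### 2.4. Heuristics and roadmap

Suppose that a slab of height $n$ relaxes in time $T(n)$, and attach a layer of height $m\asymp n$ below it. A piece of the new layer can relax once it is shielded from above by a barrier of empty sites, which plays the role of the droplet in [13]. The slab produces such a barrier in time about $T(n)/\kappa$, where $\kappa$ is the probability of the barrier. If $\kappa$ is bounded below at every scale, we get $T(n+m)\le CT(n)$, and hence a power law. This is the accounting of the bisection method of [1].

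The difficulty is that critical oriented percolation is anisotropic. Clusters of height $m$ have a width $W$ much smaller than $m$, and one can only expect barriers of width $O(W)$ to have probability of order one. So the new layer must be cut into columns of width $W$. However, a column depends on both of its neighbours, and in an unfavourable configuration its dependence spreads over a distance $m$.

We therefore impose, as a long-range constraint, that no open path crosses the neighbouring columns sideways. The inequalities of [13, 15] would require this constraint to fail with probability $m^{-\Omega(1)}$. That forces columns of width $W\log m$, and it leads to a bound $\exp(O(\log^2 n))$. Theorem 3.1 shows that a small *constant* failure probability is enough.

Section 3 contains the Poincaré inequalities and Section 4 the percolation estimates. Theorem 1 is proved in Section 5, and Theorems 2 and 3 in Section 6. The longer percolation arguments are deferred to the Appendix.

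## 3. Constrained Poincaré inequalities

Let $B$ be a finite set of sites with a total order $\prec$, partitioned into sets that we call *columns*. For $v$ in the column $P$, put
$$P_v=\{w\in P:w\succeq v\},\qquad d_vf=\mu_{P_v\setminus\{v\}}f-\mu_{P_v}f .$$
These are martingale differences within the column. Hence, for every $v\in P$,
$$\sum_{w\in P_v}\mu_{P_v}\big((d_wf)^2\big)=\operatorname{Var}_{P_v}(f).\tag{3.1}$$

### 3.1. An inequality with column constraints

**Theorem 3.1.** *Assign to each column $P$ a set $\mathcal N(P)$ of other columns, so that no column belongs to more than $\Delta\ge1$ of these sets. For each $v\in P$, let $a_v$ be the indicator of an event that depends only on the sites $w\succ v$ lying in the columns of $\mathcal N(P)$. If $\mu(a_v=0)\le1/(16\Delta)$ for all $v$, then every function $f$ of the variables in $B$ satisfies*
$$\operatorname{Var}(f)\le3\sum_{v\in B}\mu\big(a_v(d_vf)^2\big).$$

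When the columns are single sites, $\mu(a_v(d_vf)^2)=\mu(a_v\operatorname{Var}_vf)$. This case is essentially the inequality of [15] used in [13]. The point of the general case is that the size of the columns does not enter the hypothesis.

*Proof.* Write $\mu_{\succ v}$ for the average over all sites $w\succ v$, and let $M_vf=\mu_{\succ v}(f-\mu_vf)$. Then
$$\operatorname{Var}(f)=\sum_v\|M_vf\|^2\qquad\text{and}\qquad M_vf=\mu_{\succ v}(d_vf).$$

Fix $v\in P$. Let $N_v$ be the set of sites $w\succ v$ in the columns of $\mathcal N(P)$, and let $O_v$ be the set of all other sites $w\succ v$. Note that $O_v\supset P_v\setminus\{v\}$. Put
$$\Pi_v=(I-\mu_{N_v})\,\mu_{O_v}\,(I-\mu_v).$$
The function $a_v-\mu(a_v)$ has mean zero and depends only on $N_v$. Therefore
$$\mu(a_v)\,M_vf=\mu_{\succ v}(a_v\,d_vf)-\mu_{N_v}\big((a_v-\mu(a_v))\,\Pi_vf\big).$$
Set $\varepsilon=1/(16\Delta)$. Since $\operatorname{Var}(a_v)\le\varepsilon$, the Cauchy–Schwarz inequality gives
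$$(1-\varepsilon)\|M_vf\|\le\|a_v\,d_vf\|+\sqrt\varepsilon\,\|\Pi_vf\|.\tag{3.2}$$

We claim that
$$\sum_v\|\Pi_vf\|^2\le\Delta\operatorname{Var}(f).\tag{3.3}$$
Expand $f$ in the orthogonal basis $\chi_F=\prod_{w\in F}(\omega_w-p)$, $F\subset B$. The operator $\Pi_v$ fixes $\chi_F$ if
$$v\in F,\qquad F\cap O_v=\emptyset,\qquad F\cap N_v\ne\emptyset,$$
and annihilates it otherwise. Suppose that these three conditions hold for some $v\in P$. Then the largest element of $F$ lies in a column of $\mathcal N(P)$, which leaves at most $\Delta$ choices for $P$ once $F$ is given. Moreover, $v$ is the largest element of $F\cap P$. So each non-empty $F$ is counted by at most $\Delta$ sites, and (3.3) follows.

Combining (3.2) and (3.3) by Minkowski's inequality, we obtain
$$\tfrac{15}{16}\operatorname{Var}(f)^{1/2}\le\Big(\sum_v\|a_v\,d_vf\|^2\Big)^{1/2}+\tfrac14\operatorname{Var}(f)^{1/2}.$$
Since $(11/16)^2>1/3$, the theorem follows. ∎

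### 3.2. Facilitation by a block that relaxes freely

The next lemma adds constraints that need not be likely. They are paid for by a single variance term, however many columns there are.

**Lemma 3.2.** *Let $A$ be a finite set disjoint from $B$. For each column $P$, let $b_P$ be the indicator of an event depending only on $A$, with $\mu(b_P)\ge\kappa$. Suppose that the columns can be split into $J$ classes within each of which the $b_P$ are independent. Let $f$ be a function on $A\cup B$ and let $g=\mu_Af$. Then, for any indicators $a_v$ depending only on $B$,*
$$\sum_{v\in B}\mu\big(a_v(d_vg)^2\big)\le\frac2\kappa\Big[\sum_P\sum_{v\in P}\mu\big(a_vb_P(d_vf)^2\big)+J\mu(\operatorname{Var}_Af)\Big].$$

*Proof.* Let $e_P=\mu_A\big((b_P-\mu(b_P))f\big)$, so that $\mu(b_P)\,g=\mu_A(b_Pf)-e_P$. Applying $d_v$ and then Cauchy–Schwarz, we get
$$(d_vg)^2\le\frac{2}{\mu(b_P)}\,\mu_A\big(b_P(d_vf)^2\big)+\frac{2}{\mu(b_P)^2}(d_ve_P)^2 .$$
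Multiply by $a_v$, integrate, and sum over $v\in P$. By (3.1), the second term contributes at most $2\|e_P\|^2/\mu(b_P)^2$.

We have $\mu(b_P)^2\ge\kappa\operatorname{Var}(b_P)$, and $e_P=0$ if $\operatorname{Var}(b_P)=0$. Within one class, the functions $b_P-\mu(b_P)$ are orthogonal in $L^2(\mu_A)$. Bessel's inequality then gives
$$\sum_P\frac{e_P^2}{\operatorname{Var}(b_P)}\le J\operatorname{Var}_A(f),$$
where the sum is over the columns with $\operatorname{Var}(b_P)>0$. This completes the proof. ∎

### 3.3. From long-range constraints to legal updates

Call a set $S$ *sheltered* if every child of a site of $S$ is either in $S$ or empty. A union of sheltered sets is sheltered. Hence each finite set $R$ has a largest sheltered subset, which we denote by $S^*(R)$.

**Lemma 3.3.** *Let $R$ be a finite set contained in $n$ consecutive rows, and let $P\subset R$ be a column. For every bounded $f$,*
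$$\sum_{v\in P}\mu\big(\mathbb 1_{\{P_v\subset S^*(R)\}}(d_vf)^2\big)\le T(n)\sum_{w\in R}\mu\big(c_w\operatorname{Var}_wf\big).$$
*The same holds if the sites outside some $U\supset R$ are held empty.*

*Proof.* The event $\{S^*(R)=S\}$ says that $S$ is sheltered and that no strictly larger subset of $R$ is. It therefore depends only on the sites outside $S$. Fix these sites so that the event holds.

The sites $v\in P$ with $P_v\subset S$ form a final segment $P'$ of $P$. By (3.1) and the convexity of the variance,
$$\sum_{v\in P'}\mu_S\big((d_vf)^2\big)=\mu_S(\operatorname{Var}_{P'}f)\le\operatorname{Var}_S(f).$$
All children of $S$ outside $S$ are empty. So the right-hand side is at most $T(n)\sum_{w\in S}\mu_S(c_w\operatorname{Var}_wf)$. Now integrate and sum over $S$. ∎

## 4. Renormalization and blocking of paths

For even $a$ and $s$, let $\mathsf H(a,s)$ be the probability that the box $[0,a]\times[0,s]$ contains an open path from its left side to its right side. By symmetry, right-to-left crossings have the same probability, and we call both kinds *lateral*. Let $\mathsf V(a,s)$ be the probability of a *vertical* crossing, from the bottom of the box to its top.

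**Proposition 4.1.** *There is $\eta>0$ such that, for every $p\le p_c$ and $r\in24\mathbb N$, there is an even integer $u=u(r)>0$ with*
$$\mathsf H(10u,r)\le1-\eta\qquad\text{and}\qquad\mathsf V(11u,r)\le1-\eta.$$

This is the part of the box-crossing property of [7] that we need. That paper treats bond percolation, so we give a proof for sites, based on its ideas, in Appendix A.1. From now on we write $W=W(r)=12u(r)$.

**Corollary 4.2 (Barriers).** *Let $p\le p_c$ and $r\in24\mathbb N$, let $m$ be even, and let $i<i'$ be integers. There is a decreasing event with the following properties.*

1. *It depends only on $[(i-1)W,(i'+1)W]\times[m,m+r]$.*
2. *Its probability is at least $\kappa(i'-i)$, where $\kappa(j):=\eta^{36(j+2)}$.*
3. *On this event, every open path starting in $[iW,i'W]\times\{m\}$ stays in $[(i-1)W,(i'+1)W]\times[m,m+r)$.*

*Proof.* Consider the boxes $[ju,(j+10)u]\times[m,m+r]$ and $[ju,(j+11)u]\times[m,m+r]$, $j\in\mathbb Z$, contained in the region of (1). Require that no box of the first kind is crossed laterally and that no box of the second kind is crossed vertically. This is an intersection of at most $36(i'-i+2)$ decreasing events, each of probability at least $\eta$. The FKG inequality gives (2).

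Take an open path as in (3), stopped on reaching row $m+r$. It cannot move a distance $11u$ sideways, since it would then cross a box of the first kind. Let its leftmost abscissa lie in $[ju,(j+1)u)$. The path cannot go beyond $(j+11)u$, since it would then cross the box over $[(j+1)u,(j+11)u]$ laterally. So it stays in the box over $[ju,(j+11)u]$, and therefore does not reach row $m+r$. ∎

In infinite volume we also need the following estimates. They are proved in Appendix A.2.

**Proposition 4.3.** *There is $\alpha\in(0,1)$ such that, for all $p\le p_c$ and $n\ge1$,*
$$\frac{(p/p_c)^n}{n+2}\le\theta_n(p)\le Cn^{-\alpha}\exp\big(-c(p_c-p)n^\alpha\big).$$

## 5. The critical square: proof of Theorem 1

### 5.1. The upper bound

Fix a multiple $K$ of $12$ such that $1-\eta^{1/K}\le1/64$.

**Proposition 5.1.** *For every $q\ge q_c$, we have $T(n+m)\le CT(n)$ in each of the following cases:*

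*(a) $m=1$ and $n\ge1$;*

*(b) $m$ is even and $n\ge(K+1)m$.*

*Proof.* Let $U$ be a finite subset of rows $0,\dots,n+m-1$, and hold all other sites empty. This can only increase the probability of a decreasing event, so the estimates of Section 4 remain valid.

Let $B$ be the part of $U$ in rows $0,\dots,m-1$, and let $A=U\setminus B$. Order $B$ so that higher rows come later. Given $f$, put $g=\mu_Af$. No site of $A$ has a child in $B$, so
$$\operatorname{Var}(f)=\mu(\operatorname{Var}_Af)+\operatorname{Var}(g)\qquad\text{and}\qquad\mu(\operatorname{Var}_Af)\le T(n)\mathcal D(f).\tag{5.1}$$
It remains to bound $\operatorname{Var}(g)$.

In case (a), take single sites as columns, so that $\operatorname{Var}(g)\le\sum_v\mu((d_vg)^2)$. Apply Lemma 3.2 with $a_v=1$, $b_{\{v\}}=c_v$, $\kappa=q_c^2$ and $J=2$. Together with (5.1), this gives $\operatorname{Var}(g)\le2q_c^{-2}(1+2T(n))\mathcal D(f)$. Since $T(n)\ge1$, case (a) follows.

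For case (b), let $r=Km$, $u=u(r)$ and $W=12u$. We use the columns
$$P^k=B\cap\{kW\le x<(k+1)W\},\qquad k\in\mathbb Z.$$

*Step 1: the long-range constraint.* For $v=(x,y)\in P^k$, let $a_v$ be the indicator that, within rows $y+1,\dots,m-1$, both of the following hold:

- no open path crosses the strip $[(k+1)W,(k+2)W-1]$ from left to right;
- no open path crosses the strip $[(k-1)W,kW-1]$ from right to left.

Let $\rho$ be the probability that $[0,10u]\times[0,m-1]$ is crossed from left to right. The box $[0,10u]\times[0,r]$ contains $K$ disjoint translates of this box. Hence $(1-\rho)^K\ge\eta$, and so $\rho\le1/64$.

Thus $\mu(a_v=0)\le1/32$. Theorem 3.1 applies with $\mathcal N(P^k)=\{P^{k-1},P^{k+1}\}$ and $\Delta=2$, and gives
$$\operatorname{Var}(g)\le3\sum_{v\in B}\mu\big(a_v(d_vg)^2\big).\tag{5.2}$$

*Step 2: the barriers.* Let $b_k$ be the indicator of the event of Corollary 4.2 for the segment $[(k-1)W,(k+2)W]\times\{m\}$. It depends only on $A$ and has mean at least $\kappa:=\kappa(3)$. The $b_k$ are independent within each residue class modulo $6$. By Lemma 3.2 and (5.1),
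$$\sum_{v\in B}\mu\big(a_v(d_vg)^2\big)\le\frac2\kappa\Big[\sum_k\sum_{v\in P^k}\mu\big(a_vb_k(d_vf)^2\big)+6T(n)\mathcal D(f)\Big].\tag{5.3}$$

*Step 3: legal updates.* Let
$$R_k=U\cap\big([(k-2)W,(k+3)W]\times[0,m+r)\big).$$
We claim that if $v\in P^k$ and $a_vb_k=1$, then $P^k_v\subset S^*(R_k)$.

Let $S$ consist of $P^k_v$ and of all sites on open paths that start at a child of a site of $P^k_v$. This set is sheltered. Each of these paths lies strictly above the row of $v$. Since $a_v=1$, it stays within $[(k-1)W,(k+2)W]$ up to and including row $m$. Since $b_k=1$, it then stays in $R_k$. So $S\subset R_k$, as claimed.

The set $R_k$ is contained in $m+r\le n$ consecutive rows, and each site lies in at most six of the sets $R_k$. By Lemma 3.3, the double sum in (5.3) is at most $6T(n)\mathcal D(f)$. Combining (5.1)–(5.3), we conclude that
$$\operatorname{Var}(f)\le\Big(1+\frac{72}{\kappa}\Big)T(n)\,\mathcal D(f).\qquad∎$$

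We now deduce the upper bounds of Theorem 1. Since $T(1)=1$, case (a) gives $T(2K+2)\le C$. For $n\ge2K+2$, apply case (b) with
$$m=2\Big\lfloor\frac{n}{2K+2}\Big\rfloor\ge\frac{n}{2K+2}.$$
Each application multiplies the height by at least $1+1/(2K+2)$ and costs a constant factor. As $T$ is non-decreasing, $T(n)\le Cn^z$ for some $z<\infty$. Finally, $\Lambda_L$ is contained in $2L-1$ rows.

### 5.2. The lower bound

A legal update can remove only an endpoint from an occupied cluster. This observation also underlies the lower bounds on trees in [3].

**Lemma 5.2.** *Let $n\ge1$ and put*
$$\lambda_n=\frac1n\log\big(1+(p\theta_{n-1})^{-1/2}\big).$$
*There is a function $f\ge0$ of the variables in $\Lambda_n$, vanishing when the origin is empty, such that*
$$\|f\|_\infty^2=\frac1{p\theta_{n-1}},\qquad\mu(f^2)\ge1,\qquad\mathcal D(f)\le4\lambda_n^2\,\mu(f^2).$$
*The last inequality holds both in infinite volume and in $\Lambda_n$ with empty boundary. Consequently, $T_{\rm rel}(q)$ and $T_{\rm rel}(q,\Lambda_n)$ are at least $q/(4\lambda_n^2)$.*

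*Proof.* Let $h$ be the number of sites in a longest open path starting at the origin, truncated at $n$. Let $f=e^{\lambda_nh}-1$. Since $\mu(h=n)=p\theta_{n-1}$, the first two properties hold.

An occupied site with $c_v=1$ is the last site of every open path through it. Emptying it can lower $h$ only if it is the endpoint of every longest open path from the origin. There is at most one such site, and emptying it lowers $h$ by one. Writing $\omega^v$ for $\omega$ with the site $v$ emptied, we get
$$\mathcal D(f)=q\sum_v\mu\big(c_v\,\omega_v\,(f(\omega)-f(\omega^v))^2\big)\le\lambda_n^2\,\mu\big((1+f)^2\big)\le4\lambda_n^2\,\mu(f^2).$$
Finally, $f$ vanishes on an event of probability $q$. By Cauchy–Schwarz, $\operatorname{Var}(f)\ge q\,\mu(f^2)$. ∎

At $p=p_c$, Proposition 4.3 gives $\lambda_L\le C(\log L)/L$. This completes the proof of Theorem 1.

## 6. Infinite volume: proofs of Theorems 2 and 3

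For $\ell\ge1$, let $a_v^\ell$ be the indicator that no open path with $\ell$ sites starts at a child of $v$. Thus $\mu(a_v^\ell=0)=\theta_\ell$. Let $R_v^\ell$ be the set of sites that can be reached from $v$ by a path, open or not, with at most $\ell$ sites.

If $a_v^\ell=1$, then $v\in S^*(R_v^\ell)$. Lemma 3.3, applied with $P=\{v\}$, gives
$$\mu\big(a_v^\ell\operatorname{Var}_vf\big)\le T(\ell)\sum_{w\in R_v^\ell}\mu\big(c_w\operatorname{Var}_wf\big).\tag{6.1}$$

We also use the semigroup $P_t^0$ of the process killed at time $\tau_0$. It is self-adjoint, and its Dirichlet form is the restriction of $\mathcal D$ to functions that vanish when the origin is empty. Let $f$ be the function of Lemma 5.2. Jensen's inequality for its spectral measure gives
$$\mathbb P_\mu(\tau_0>t)\ge\frac{\mu(fP_t^0f)}{\|f\|_\infty^2}\ge\frac{\mu(f^2)}{\|f\|_\infty^2}\,e^{-t\mathcal D(f)/\mu(f^2)}\ge p\,\theta_{n-1}\,e^{-4\lambda_n^2t}.\tag{6.2}$$

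### 6.1. Proof of Theorem 2

Let $\ell=\lceil\delta^{-2/\alpha}\rceil$. By Proposition 4.3, $\theta_\ell\le Ce^{-c/\delta}$. Hence $16(\ell+1)^2\theta_\ell\le1$ for small $\delta$.

Let $f$ be a local function, and let $B$ be a finite set containing $R_v^{\ell+1}$ for every $v$ in the support of $f$. Order $B$ so that higher rows come later. Apply Theorem 3.1 with single sites as columns and $\Delta=(\ell+1)^2$, taking $a_v=a_v^\ell$ on the support of $f$ and $a_v=1$ elsewhere. Using (6.1), we obtain
$$\operatorname{Var}(f)\le3\sum_v\mu\big(a_v^\ell\operatorname{Var}_vf\big)\le3(\ell+1)^2\,T(\ell)\,\mathcal D(f).$$
By Theorem 1, $T_{\rm rel}(q)\le\delta^{-O(1)}$. The upper bound on $\mathbb E_\mu(\tau_0)$ follows from (2.1).

For the lower bounds, Proposition 4.3 gives
$$\limsup_{n\to\infty}\lambda_n\le\tfrac12\log(p_c/p)=O(\delta).$$
So $T_{\rm rel}(q)=\Omega(\delta^{-2})$ by Lemma 5.2. Next take $n=\lceil1/\delta\rceil$, for which $\theta_{n-1}\ge c\delta$ and $\lambda_n\le C\delta\log(1/\delta)$. Integrating (6.2) over $t$ gives the lower bound on $\mathbb E_\mu(\tau_0)$. ∎

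### 6.2. Proof of Theorem 3

For the lower bound, use (6.2) with $n=\lceil\sqrt t\log t\rceil$. Then $\theta_{n-1}\ge1/(n+1)$ and $\lambda_n^2t\le C$.

For the upper bounds, suppose that $\|f\|_\infty\le1$ and $\mathcal D(f)\le1/t$. By (6.1), Theorem 1 and Proposition 4.3,
$$\mu(\operatorname{Var}_vf)\le\frac{T(\ell)}{t}+\theta_\ell\le Ct^{-2b}\tag{6.3}$$
for some $b>0$, where we chose $\ell=\lceil t^{1/(2z)}\rceil$.

First take $f(\omega)=\mathbb P_\omega(\tau_0>t)$. The spectral theorem gives $\mathcal D(f)\le1/t$. Since $f$ vanishes when the origin is empty,
$$\mu(\operatorname{Var}_0f)=q\,\mu(f^2)=q\,\mathbb P_\mu(\tau_0>2t).$$
So (6.3) bounds the tail of $\tau_0$.

Next let $g$ depend on a finite set $S$, with $\mu(g)=0$ and $\|g\|_\infty\le1$. Take $f=e^{2t\mathcal L}g$, for which again $\mathcal D(f)\le1/t$. Since $\mu(g\,\mu_Sf)=0$,
$$\operatorname{Var}(e^{t\mathcal L}g)=\mu\big(g(f-\mu_Sf)\big)\le\Big(\sum_{v\in S}\mu(\operatorname{Var}_vf)\Big)^{1/2}\le C|S|^{1/2}t^{-b}.\qquad∎$$

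## Appendix A

We use the square-root trick, a consequence of FKG: if a union of $k$ increasing events has probability at least $1-\varepsilon$, then one of them has probability at least $1-\varepsilon^{1/k}$. Below, "close to $1$" means above an absolute threshold that does not depend on $p$, $u$ or $s$. The integers $u$ and $s$ are even.

### A.1. Proof of Proposition 4.1

**Claim A.1.** *If $\mathsf H(14u,s)$ and $\mathsf V(12u,2s)$ are close to $1$, then $p>p_c$.*

*Proof.* Call $(i,j)\in\mathbb L$ *good* if both of the following hold:

- the box $[2ui,2ui+12u]\times[js,(j+2)s]$ is crossed vertically;
- the boxes over $[2ui,2ui+14u]$ and $[2ui-2u,2ui+12u]$, in rows $[(j+1)s,(j+2)s]$, are each crossed laterally in both directions.

Suppose that $(i,j)$ and $(i\pm1,j+1)$ are good. In rows $[(j+1)s,(j+2)s]$, their vertical crossings lie in a common box of width $14u$. Either they meet there, or one of the two lateral crossings of that box leads from the first to the second. So an infinite path of good sites yields an infinite open path.

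The good events have bounded range of dependence. If their probability is close enough to $1$, they dominate a product measure of density greater than $p_c$, by [11]. The hypothesis concerns finitely many sites, so it survives a small decrease of $p$. Hence $p>p_c$. ∎

**Claim A.2.** $\ \mathsf H(14u,2s)\ge\mathsf H(10u,s)^2\big(1-\sqrt{1-\mathsf V(12u,2s)}\big)$.

*Proof.* View a left-to-right crossing of $[-10u,0]\times[0,s]$ as a function $\lambda$ of the row, equal to $-\infty$ before its first row and to $+\infty$ after its last row $y_\lambda$. The pointwise maximum of two open crossings is an open crossing. So if an open crossing exists, there is a largest one, $\Gamma$. The event $\{\Gamma=\lambda\}$ depends only on the set $D_\lambda$ of sites $(x,y)$ of the box with $x\ge\lambda(y)$.

Fix $\lambda$, and let $\gamma$ be a path from the bottom to the top of $[-6u,6u]\times[0,2s]$ with $\gamma(y_\lambda)\le0$. It is to the right of $\lambda$ in the first row of $\lambda$, and weakly to its left in row $y_\lambda$. Hence it meets $\lambda$, and after their last meeting it avoids $D_\lambda$.

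Consider the event that some such $\gamma$ is open after its last meeting with $\lambda$. It is independent of $\{\Gamma=\lambda\}$. By reflection and the square-root trick, its probability is at least $1-\sqrt{1-\mathsf V(12u,2s)}$.

Let $E$ be the increasing event that some open path goes from $\{-10u\}\times[0,s]$ to row $2s$ and lies in $[-6u,6u]$ in rows $[s,2s]$. Summing over $\lambda$, we have shown that
$$\mu(E)\ge\mathsf H(10u,s)\big(1-\sqrt{1-\mathsf V(12u,2s)}\big).$$
Suppose that $E$ occurs and that $[-6u,4u]\times[s,2s]$ is crossed from left to right. The path given by $E$ either meets this crossing or itself passes to the right of $4u$. In both cases $[-10u,4u]\times[0,2s]$ is crossed from left to right. The claim follows from FKG. ∎

Combining the two claims, we see that
$$\text{if }\mathsf H(10u,s)\text{ and }\mathsf V(12u,4s)\text{ are close to }1,\text{ then }p>p_c.\tag{A.1}$$

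**Claim A.3.** *Let $r\in24\mathbb N$. If $\mathsf H(10u,r)$ and $\mathsf V(12u,r)$ are close to $1$, then $p>p_c$.*

*Proof.* Write $r=12\sigma$. By the square-root trick and translation invariance, there is $k\in\{0,\dots,11\}$ such that the following event $F$ has probability close to $1$: an open path in the strip $[0,10u]$ goes from $\{0\}\times[0,\sigma]$ to $\{10u\}\times[k\sigma,(k+1)\sigma]$.

If $k\le2$, then $\mathsf H(10u,3\sigma)$ is close to $1$, and (A.1) applies with $s=3\sigma$.

Suppose that $k\ge3$. For $j=0,\dots,24$, let $F_j$ be $F$ shifted upwards by $2j\sigma$, and reflected in the axis of the strip when $j$ is odd. With probability close to $1$ all these events occur. Let $\gamma_j$ be the corresponding paths.

We show by induction that an open path in the strip joins the start of $\gamma_0$ to the end of $\gamma_j$. Given such a path, note that $\gamma_{j+1}$ starts on the side where this path ends. It starts in a row that this path visits, and it ends in a higher row than this path does. The two paths therefore meet, which proves the induction step.

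Taking $j=24$, we obtain a vertical crossing of $[0,10u]\times[\sigma,49\sigma]$. So $\mathsf V(12u,4r)$ is close to $1$, and (A.1) applies with $s=r$. ∎

By Claim A.3, there is $\eta_0>0$ such that
$$\min\{\mathsf H(10u,r),\mathsf V(12u,r)\}\le1-\eta_0$$
for all $p\le p_c$, all even $u$ and all $r\in24\mathbb N$. Let $u$ be the least positive even integer with $\mathsf H(10u,r)\le1-\eta_0$. It exists because $\mathsf H(a,r)=0$ for $a>r$.

If $u\ge24$, then minimality gives
$$\mathsf V(11u,r)\le\mathsf V(12(u-2),r)\le1-\eta_0.$$
If $u<24$, replace $u$ by $24$. The bound on $\mathsf H$ still holds, and emptying the bottom row shows that $\mathsf V(264,r)\le1-q_c^{133}$. The proposition follows with $\eta=\min\{\eta_0,q_c^{133}\}$. ∎

### A.2. Proof of Proposition 4.3

*The lower bound.* Let $a$ and $s$ be even, and divide each row into *cells* $[ja,(j+1)a)$. Let $N_{a,s}$ be the number of cells of row $s$ reached by open paths that start at a child of a site in cell $0$ of row $0$. Then
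$$\mu(N_{a,s})\ge1\qquad\text{at }p=p_c.\tag{A.2}$$
Indeed, the probability that such paths reach row $ks$ is at most $\mu(N_{a,s})^k$. If (A.2) failed, then by continuity there would be no percolation at some $p>p_c$.

Taking $a=2$ gives $\theta_s(p_c)\ge1/(s+1)$ for even $s$. Hence $\theta_n(p_c)\ge1/(n+2)$ for all $n$. Now retain each occupied site independently with probability $p/p_c$. A given path with $n$ sites survives with probability $(p/p_c)^n$, which proves the lower bound.

*Growth of the width.* Let $p=p_c$. We claim that, for a large even constant $M$,
$$W(M^2r)>3W(r)\qquad\text{for all }r\in24\mathbb N.\tag{A.3}$$
Suppose not, and write $u=u(r)$, $W=W(r)$ and $s=Mr$. Then $\mathsf H(30u,M^2r)\le1-\eta$. Using $M/2$ disjoint translates of a box of height $s$, we get
$$\rho:=\mathsf H(30u,s)\le1-\eta^{2/M}.$$

Consider cells of length $a=3W$. To reach cell $j$ of row $s$ with $|j|\ge2$, a path must cross $|j|-1$ disjoint strips laterally. This has probability at most $\rho^{|j|-1}$.

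To reach one of the three central cells, a path must either cross one of the two strips adjacent to cell $0$, or stay within $[-3W,6W]$. In the second case it must avoid the $M/2$ independent barriers given by Corollary 4.2 for $m=r,3r,\dots,(M-1)r$. Therefore
$$\mu(N_{3W,s})\le\frac{2\rho}{1-\rho}+3\Big(2\rho+(1-\kappa(9))^{M/2}\Big).$$
For large $M$ this is less than $1$, contradicting (A.2).

*Decay at $p_c$.* Let $r_j=24M^{2j}$ and $W_j=W(r_j)$. Let $E_j$ be the event that both of the following hold:

- neither $[W_j,2W_j]\times[0,r_j]$ nor its mirror image is crossed laterally in the outward direction;
- the event of Corollary 4.2, with $r=r_j$, holds for the segment $[-2W_j,2W_j]\times\{r_j\}$.

By FKG, $\mu(E_j)\ge\eta^2\kappa(4)$. By (A.3), the events $E_j$ depend on disjoint sets of sites. On $E_j$, no open path from a child of the origin reaches row $2r_j$. Hence $\theta_n(p_c)\le Cn^{-\alpha}$ for some $\alpha\in(0,1)$.

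*Decay below $p_c$.* We argue as in [6], using the inequality of O'Donnell, Saks, Schramm and Servedio [16]. It states that if a randomized algorithm determines an event $E$ and reveals each site with probability at most $\beta$, then
$$\mu(E)(1-\mu(E))\le\beta\sum_v\mu(v\text{ is pivotal for }E).$$

Let $E$ be the event defining $\theta_n$. Choose a row $k\in\{1,\dots,n\}$ uniformly. Among the sites on which $E$ depends, explore all open paths that start in row $k$ and all those that end there. This determines $E$. Given $k$, a site of row $y$ is revealed with probability at most $\theta_{|y-k|}$. For $p\le p_c$ we may therefore take
$$\beta=\frac2n\sum_{i<n}\theta_i(p_c)\le Cn^{-\alpha}.$$
Since $1-\theta_n\ge q_c^2$, Russo's formula gives $\frac{d}{dp}\log\theta_n\ge cn^\alpha$ for $p\le p_c$. Integrating from $p$ to $p_c$ completes the proof. ∎
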